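\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\cliff}{cliff}
\DeclareMathOperator{\gon}{gon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
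\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Prym-Torelli for high Clifford index]{There are no counter-examples of high Clifford index to Prym-Torelli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Let $\cR_g$ be the moduli space of connected \'etale double covers $\kappa:\tX\ra X$ of smooth projective curves of genus $g$. Sending a cover to its principally polarized Prym variety defines the {\it Prym map}
$$
pr_g:\cR_g\ra\cA_{g-1}.
$$
We call $pr_g$ {\it injective at} $\kappa$ if $\kappa$ is the only point of its fiber. By Friedman-Smith \cite{fs} and Kanev \cite{ka} this holds for general $\kappa$ when $g\geq7$. Donagi's tetragonal construction \cite{do} gives exceptions among the curves with a $g^1_4$, and he conjectured that there are no others. Verra \cite{ve} found further exceptions, the plane sextics, which have genus $10$. All these curves have Clifford index at most $2$.

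The main theorem of Izadi and Lange \cite[Theorem 0.1]{il} asserts that, for every $N$, some curve $X$ with $\cliff X\geq N$ has the property that the Prym map fails to be injective at each of its \'etale double covers. This note began as a search for a simpler proof of that theorem. We do not give one, because {\it the theorem is false}. We prove instead that Donagi's conjecture, in the above form, holds from genus $11$ on.

\begin{theorem}\label{main}
Let $X$ be a smooth projective curve of genus $g\geq11$ without a $g^1_4$. Then $pr_g$ is injective at every connected \'etale double cover of $X$.
\end{theorem}

Verra's examples show that $11$ cannot be replaced by $10$.

\begin{corollary}\label{cor}
If $\cliff X\geq5$, the Prym map is injective at every connected \'etale double cover of $X$. Hence \cite[Theorem 0.1]{il} fails for every $N\geq5$, even if non-injectivity is required at only one cover of $X$.
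\end{corollary}

For $N\leq2$ there are the examples of Donagi and Verra. For $N=3,4$ an example would have genus between $7$ and $10$, and we do not decide whether one exists. The error in \cite{il} is the claim that a certain isogeny is divisible by $2$; we refute this claim directly in Section \ref{secerror}. The computation of cohomology classes in \cite[Theorem 0.2]{il} is not discussed here.

The strategy is due to Welters \cite{we2}. He recovered a general cover of large genus from a surface $\Sigma$, birational to $\tX^{(2)}$, which parametrizes translates of the theta divisor $\Xi$ containing $\Sing\Xi$. Debarre \cite{de} obtained the same surface from the stable singularities for general tetragonal curves of large genus. To remove the generality assumption we use the Picard sheaf $Q$, a sheaf of rank $2$ on $\Xi$ studied by Naranjo \cite{na}. We show that a twist $\Lambda^2Q\otimes\alpha$ can have sections only for $\alpha\in\Sigma$ (Section \ref{secwedge}). A local computation then lets us carry such sections from one cover to any other cover with the same Prym variety (Section \ref{seccomp}). The closest precedent for the first step is the work of Lahoz and Naranjo \cite{ln}, who use Picard sheaves to find the translates of $\Xi$ containing the Brill-Noether locus $V^2$. The complexes we use are global forms of the pieces of the J\'ozefiak-Pragacz resolution of submaximal Pfaffians \cite{jp}. No result of \cite{il} is used in the proof.

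All varieties are complex, and linear series may have base points.

\section{\bf Known facts on the Prym theta divisor}\label{secknown}

\subsection{}
Let $\kappa:\tX\ra X$ be a point of $\cR_g$, with involution $\iota$ and Prym variety $P$. Put
\begin{gather*}
A=\{L\in\Pic^{2g-2}\tX \;|\; \Nm L=\omega_X,\ h^0(L)\text{ even}\},\\
\Xi=\{L\in A\;|\;h^0(L)>0\}.
\end{gather*}
By Mumford \cite{mu2}, $A$ is a translate of $P$, of dimension $g-1$; the reduced divisor $\Xi$ defines the principal polarization; and the theta divisor of $\tX$ cuts out $2\Xi$ on $A$. Moreover, the dual $J\tX\ra\Pic^0P$ of the inclusion $P\subset J\tX$ has kernel $\kappa^*JX$.

Let $q:\tX\times A\ra A$ be the projection. Choose a Poincar\'e bundle $\cL$ on $\tX\times A$ whose restrictions $\cL_x$ to the fibers $\{x\}\times A$ lie in $\Pic^0A$. It is unique up to a twist by $\Pic^0A$. The {\it Picard sheaf} is
$$
Q=R^1q_*\cL .
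$$
Its fiber at $L$ is $H^1(L)$. As $q_*\cL=0$, the complex $Rq_*\cL[1]$ is represented by a resolution by vector bundles
\begin{equation}\label{res}
0\lra F_1\stackrel{d}{\lra}F_0\lra Q\lra0 .
\end{equation}

The following Pfaffian description comes from Mumford's construction in \cite{mu1}; see also \cite{dp,sv2}.

\begin{lemma}\label{skew}
Let $L\in\Xi$, $n=h^0(L)$, and let $(R,\fm)$ be the local ring of $A$ at $L$. Over $R$, the sheaf $Q$ is the cokernel of a skew-symmetric $n\times n$ matrix $a$ with entries in $\fm$. The Pfaffian of $a$ is a local equation of $\Xi$.
\end{lemma}

\begin{proof}
Over a neighborhood of $L$, the norm is a nondegenerate $\omega_X$-valued quadratic form on the rank $2$ bundle $G=(\kappa\times1)_*\cL$. Let $D$ be a reduced divisor of large degree on $X$. Let $V$, $W_1$, $W_2$ be the direct images on $A$ of $G(D)/G(-D)$, $G(D)$, $G/G(-D)$. The sum of residues makes $V$ an orthogonal bundle, in which $W_1$ and $W_2$ are maximal isotropic subbundles of rank $2\deg D$. The map $W_1\ra V/W_2$ represents $Rq_*\cL$.

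At $L$ the two subspaces have even dimension and meet in even dimension $n$. So they belong to the same family, and near $L$ they have a common isotropic complement $W_3\cong W_2^*$. Then $W_1$ is the graph of a skew-symmetric map $W_2\ra W_2^*$, which represents $Rq_*\cL$. Splitting off invertible $2\times2$ blocks leaves $a$. Finally, $\det a$ is an equation of $2\Xi$.
\end{proof}

Thus $\Xi$ has multiplicity at least $n/2$ at $L$, and $Q$ is an $\cO_\Xi$-module. It is free of rank $2$ over $\cO_\Xi$ where $n=2$, in particular at the smooth points of $\Xi$.

\subsection{}
The {\it exceptional locus} of $\kappa$ is
$$
E=\{L\in A\;|\;L\cong(\kappa^*M)(B)\text{ with }h^0(X,M)\geq2,\ B\geq0\}.
$$
Call a point of $A$ {\it mild} if it is not in $\Sing\Xi$, or if it is a double point of $\Xi$ whose tangent cone has rank at least $5$. This notion depends only on $(A,\Xi)$. The argument for the next lemma goes back to \cite{mu2,we1}; see also \cite{sv1}.

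\begin{lemma}\label{open}
Assume $\dim E\leq g-8$. Then there is an open set $U\subset A$, with complement of codimension at least $7$, such that all points of $U$ are mild and $h^0(L)=4$ for all $L\in U\cap\Sing\Xi$.
\end{lemma}

\begin{proof}
Let $L\in\Xi\setminus E$, and let $s_1,\dots,s_n$ be a basis of $H^0(L)$. The cotangent space of $A$ is the anti-invariant part $H^0(\omega_{\tX})^-$. Since $L\otimes\iota^*L=\omega_{\tX}$, we have a map
$$
\beta:\Lambda^2H^0(L)\lra H^0(\omega_{\tX})^-,\qquad s\wedge t\longmapsto s\,\iota^*t-t\,\iota^*s .
$$
The linear part of $a$ is the cup product $T_LA\otimes H^0(L)\ra H^1(L)$ (see \cite[Ch.~IV, \S4]{acgh}). By Serre duality it is the matrix $(\beta_{ij})=(\beta(s_i\wedge s_j))$, up to left and right multiplication by constant invertible matrices.

If $\beta(s\wedge t)=0$ with $s,t$ independent, then $s/t$ is a nonconstant function on $X$, and so $L\in E$. Hence $\bP(\ker\beta)$ misses the Grassmannian of pencils, which has dimension $2n-4$. So $\beta$ has rank at least $2n-3$.

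If $n=2$, this says that $\Xi$ is smooth at $L$.

If $n=4$, the quadratic term of the Pfaffian of $a$ is a nonzero constant times $\beta_{12}\beta_{34}-\beta_{13}\beta_{24}+\beta_{14}\beta_{23}$, as one sees by comparing squares. Its rank is that of the Pl\"ucker form on the annihilator of $\ker\beta$. Now $\ker\beta$ is zero or is spanned by an indecomposable, that is non-isotropic, vector. So the rank is $6$ or $5$.

If $n\geq6$, the locus $h^0=n$ is given near $L$ by the vanishing of $a$, and has codimension at least $2n-3\geq9$ there.

We may therefore take for $U$ the complement of $\overline E\cup\{h^0\geq6\}$.
\end{proof}

\section{\bf The exterior square of $Q$}\label{secwedge}

In this section $\kappa$ is any cover such that
\begin{equation}\label{hyp}
g\geq7\quad\text{and}\quad \Sing\Xi\text{ has codimension at least $5$ in }A .
\end{equation}
Then $\Xi$ is normal and connected, hence irreducible. Let $j$ be the inclusion of $A\setminus\Sing\Xi$ in $A$, and let $\theta$ denote a local equation of $\Xi$. We write $\pd$ for the maximum of the projective dimensions of the stalks over $\cO_A$. The Auslander-Buchsbaum formula and the depth criterion for local cohomology give the following standard fact.

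\smallskip
$(*)$ {\it If $G$ is coherent on $A$ and $\pd G\leq k$, local sections of $G$ extend uniquely across closed subsets of codimension at least $k+2$ in $A$.}
\smallskip

Put $\det Q=j_*j^*\Lambda^2Q$, and let $\delta:\Lambda^2Q\ra\det Q$ be the natural map.

\begin{lemma}\label{det}
The sheaf $\det Q$ is a line bundle on $\Xi$. For a suitable choice of $\cL$ it is isomorphic to $\cO_\Xi(\Xi)$.
\end{lemma}

\begin{proof}
In Lemma \ref{skew} write $n=2m$, and regard $a$ as an element of $\Lambda^2F$ with $F=R^n$. Then $\Lambda^2Q$ is the quotient of $\Lambda^2F$ by the elements $v\wedge i_\varphi a$, where $v\in F$, $\varphi\in F^*$ and $i_\varphi$ is contraction. The product of such an element with $a^{m-1}$ is $\frac1m\varphi(v)a^m$, a multiple of $\theta$. So
\begin{equation}\label{delta}
w\longmapsto w\wedge a^{m-1}\in\Lambda^nF/\theta\Lambda^nF\cong R/(\theta)
\end{equation}
defines a map $\Lambda^2Q\ra\cO_\Xi$ near $L$. At the smooth points of $\Xi$ the matrix $a$ has corank $2$, so $a^{m-1}\neq0$ and the map is an isomorphism. Since $\Xi$ is normal, $\det Q$ is locally isomorphic to $\cO_\Xi$, and $\delta$ is given by \eqref{delta}.

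We have $\cL\otimes\iota^*\cL\cong\omega_{\tX}\boxtimes\lambda$ for some $\lambda\in\Pic^0A$. Relative duality gives $\mathcal{E}xt^1(Q,\cO_A)\cong Q\otimes\lambda^{-1}$. On the smooth locus of $\Xi$ the left side is $\mathcal{H}om(Q,\cO_\Xi(\Xi))$. Taking determinants, we find that $\det Q\otimes\lambda^{-1}(-\Xi)$ has trivial square there, hence on all of $\Xi$. By the Lefschetz theorem $H^1(A,\bZ/2)=H^1(\Xi,\bZ/2)$, so this bundle comes from $\Pic^0A$. Thus $\det Q\cong\cO_\Xi(\Xi)\otimes\gamma$ with $\gamma\in\Pic^0A$. Now twist $\cL$ by a square root of $\gamma^{-1}$.
\end{proof}

From now on $\cL$ is chosen in this way. The image of $\delta$ is then $\cI(\Xi)$ for an ideal sheaf $\cI\subset\cO_\Xi$. Define
$$
u:\tX\lra\Pic^0A,\qquad u(x)=\cL_x^{-1},
$$
extend $u$ additively to divisors, and put
$$
\Sigma=\{u(x+y)\;|\;x,y\in\tX\}\subset\Pic^0A .
$$

Consider the tensor square of the complex $F_\bullet=[F_1\ra F_0]$ of \eqref{res}. The exchange of the two factors, with the usual sign rule, splits it into an invariant and an anti-invariant part,
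$$
F_\bullet\otimes F_\bullet=D^+_\bullet\oplus D^-_\bullet .
$$
These are complexes $D^\pm_2\ra D^\pm_1\ra D^\pm_0$ of vector bundles. Their homology sheaves in degree $0$ are $\Sym^2Q$ for $D^+$ and $\Lambda^2Q$ for $D^-$. In degree $2$ there is no homology, because $\pd Q\leq1$. Denote the homology in degree $1$ by $T^\pm$, so that $T^+\oplus T^-=\mathcal{T}or_1(Q,Q)$.

\begin{lemma}\label{tor}
We have
$$
T^+\cong\cO_\Xi,\qquad T^-\cong(\Sym^2Q)(-\Xi),\qquad \pd\Lambda^2Q\leq5 .
$$
\end{lemma}

\begin{proof}
Away from $\Sing\Xi$ the sheaf $Q$ is locally free over $\cO_\Xi$, so that $\mathcal{T}or_1(Q,Q)=Q\otimes Q(-\Xi)$ there. Explicitly, if $v,w$ are local sections of $F_0$, then $v\otimes w\otimes\theta$ corresponds to the cycle
$$
c(v,w)=d^{-1}(\theta v)\otimes w-v\otimes d^{-1}(\theta w).
$$
The exchange of factors sends $c(v,w)$ to $-c(w,v)$. Therefore
$$
j^*T^+=j^*(\Lambda^2Q)(-\Xi),\qquad j^*T^-=j^*(\Sym^2Q)(-\Xi).
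$$
By $(*)$ we have $Q=j_*j^*Q$. As $\mathcal{T}or_1(Q,Q)$ is the kernel of $F_1\otimes Q\ra F_0\otimes Q$ and $j_*$ is left exact, also $T^\pm=j_*j^*T^\pm$. Hence $T^+=(\det Q)(-\Xi)\cong\cO_\Xi$.

Let $Z^\pm\subset D_1^\pm$ be the sheaf of cycles. The exact sequences
\begin{gather*}
0\ra D_2^\pm\ra Z^\pm\ra T^\pm\ra0,\\
0\ra Z^\pm\ra D_1^\pm\ra D_0^\pm\ra H_0(D^\pm)\ra0
\end{gather*}
show that $\pd H_0(D^\pm)\leq\pd T^\pm+2$. For the sign $+$ this gives $\pd\Sym^2Q\leq3$. By $(*)$ and \eqref{hyp} we get $\Sym^2Q=j_*j^*\Sym^2Q$, whence $T^-\cong(\Sym^2Q)(-\Xi)$. The inequality for the sign $-$ now gives $\pd\Lambda^2Q\leq5$.
\end{proof}

\begin{proposition}\label{vanish}
If $\alpha\in\Pic^0A$ is not in $\Sigma$, then $H^0(\Lambda^2Q\otimes\alpha)=0$.
\end{proposition}

\begin{proof}
Place $D^\pm_i$ in cohomological degree $-i$. By Lemma \ref{tor}, the triangles $T^\pm[1]\ra D^\pm\ra H_0(D^\pm)$ give exact sequences
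\begin{gather*}
\bH^0(D^-\otimes\alpha)\ra H^0(\Lambda^2Q\otimes\alpha)\ra H^2(\Sym^2Q\otimes\alpha(-\Xi)),\\
\bH^2(D^+\otimes\alpha(-\Xi))\ra H^2(\Sym^2Q\otimes\alpha(-\Xi))\ra H^4(\cO_\Xi\otimes\alpha(-\Xi)).
\end{gather*}
It suffices to show that the two groups on the left and the last group on the right vanish.

The inverse of an ample bundle on $A$ has cohomology only in degree $g-1\geq6$. The last group lies between $H^4(\alpha(-\Xi))$ and $H^5(\alpha(-2\Xi))$, so it is zero.

Let $\cL_1,\cL_2$ be the two pull-backs of $\cL$ to $\tX\times\tX\times A$. For any line bundle $H$ on $A$, the K\"unneth formula gives
$$
\bH^i(D^+\otimes H)\oplus\bH^i(D^-\otimes H)=H^{i+2}(\tX\times\tX\times A,\ \cL_1\otimes\cL_2\otimes H).
$$
We compute the right side by projecting to $\tX\times\tX$. On the fiber over $(x,y)$ the bundle is $\cL_x\otimes\cL_y\otimes H$. For $H=\alpha$ this is a nontrivial element of $\Pic^0A$, since $\alpha\notin\Sigma$. It has no cohomology, so the right side vanishes for all $i$. For $H=\alpha(-\Xi)$ it has cohomology only in degree $g-1$, so the right side vanishes for $i+2<g-1$, in particular for $i=2$.
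\end{proof}

\begin{remark}
Here is a numerical check. For $g=7$, using $\mathrm{ch}\,Q=2[\Xi]$, the two triangles give
$$
\chi(\Lambda^2Q)=\chi(D^+(-\Xi))+\chi(\cO_\Xi(-\Xi))=48-63=-15.
$$
This equals $\chi(\cO_\Xi(\Xi))-16$, in agreement with the $16$ points with $h^0=4$ on a general Prym variety of dimension $6$ (see \cite{dp}).
\end{remark}

\section{\bf Comparison of two covers with the same Prym variety}\label{seccomp}

\subsection{}
Keep the assumption \eqref{hyp}. We first study $\delta$ at a mild point $L\in\Xi$. As $\Xi$ has multiplicity at most $2$ at $L$, we have $h^0(L)\leq4$. If $h^0(L)=2$, then $\delta$ is an isomorphism at $L$.

Suppose $h^0(L)=4$, and use the notation of the proof of Lemma \ref{det}. Let $e_1,\dots,e_6$ be a basis of $\Lambda^2\bC^4$ which is orthonormal for the wedge product, and write
$$
a=\sum a_ie_i,\qquad \theta=a\wedge a=\sum a_i^2,\qquad I=(a_1,\dots,a_6)\subset R .
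$$
By \eqref{delta} we have $\delta(e_i)=a_i$, so $\cI_L=I/(\theta)$. Since $L$ is mild, the image of the differential of $(a_1,\dots,a_6)$ at $L$ is either $\bC^6$ or a nondegenerate hyperplane. After an orthogonal change of basis we are in one of two cases:
\begin{itemize}
\item[(i)] $a_1,\dots,a_6$ are part of a regular system of parameters of $R$;
\item[(ii)] $a_1,\dots,a_5$ are part of such a system, and $a_6\in\fm^2$.
\end{itemize}
In case (ii) the scheme defined by $I$ might be non-reduced or of codimension $5$. The next two lemmas allow for both possibilities.

\begin{lemma}\label{intrinsic}
Let $L$ be a mild point with $h^0(L)=4$, and let $J\subset R$ be generated by $\theta$ and its partial derivatives. Then
$$
I=\{h\in R\;|\;h^2\in J\}.
$$
In particular, $\cI_L$ is determined by $(A,\Xi)$.
\end{lemma}

\begin{proof}
In case (i), $J=I$ is a prime ideal. In case (ii), complete $a_1,\dots,a_5$ to a regular system of parameters, and let $\partial_i=\partial/\partial a_i$ for $i\leq5$. The elements
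$$
b_i=\tfrac12\partial_i\theta=a_i+a_6\,\partial_ia_6\qquad(1\leq i\leq5)
$$
lie in $J$, and $I=(b_1,\dots,b_5,a_6)$. The ring $\overline R=R/(b_1,\dots,b_5)$ is regular, hence factorial. Let $f$ be the image of $a_6$ in $\overline R$. Then $I\overline R=(f)$, and the image of $\theta$ is
$$
\overline\theta=f^2\Bigl(1+\sum_{i\leq5}\overline{\partial_ia_6}^{\,2}\Bigr),
$$
a unit times $f^2$. So $h\in I$ implies $h^2\in J$.

For the converse, note that the matrix $(\partial_ib_k)$ is invertible. So every derivation of $R$ is the sum of an $R$-linear combination of $\partial_1,\dots,\partial_5$ and a derivation killing all $b_k$. The latter descends to $\overline R$. Hence $J\overline R$ is generated by $\overline\theta$ and derivatives of $\overline\theta$. Let $h^2\in J$. If $f=0$, then $J\overline R=0$, so $\overline h=0$ and $h\in I$. If $f\neq0$, let $\varpi$ be a prime factor of $f$ of multiplicity $k$. Then $\varpi^{2k-1}$ divides $\overline\theta$ and its derivatives, hence also $\overline h^2$. Thus $\varpi^k$ divides $\overline h$. It follows that $f$ divides $\overline h$, that is, $h\in I$.
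\end{proof}

\begin{lemma}\label{split}
Over any open set $U\subset A$ consisting of mild points, the surjection $\delta:\Lambda^2Q\ra\cI(\Xi)$ splits.
\end{lemma}

\begin{proof}
Let $K=\ker\delta$, and let $K^\perp$ be the kernel of the map $\Lambda^2Q\ra\mathcal{H}om(K,\Lambda^4Q)$ given by the wedge product. Both are globally defined coherent subsheaves. It suffices to show that $\Lambda^2Q=K\oplus K^\perp$ at each $L\in U$. This is clear where $K=0$, so we may assume $h^0(L)=4$.

The relation $v\wedge i_\varphi a$ is the result of applying $v\otimes\varphi\in\mathfrak{gl}(F)$ to $a$. The image of $\mathfrak{gl}_4$ in $\mathfrak{gl}(\Lambda^2\bC^4)$ is $\bC\oplus\mathfrak{so}_6$. Hence
$$
(\Lambda^2Q)_L=R^6/\langle\,a,\ a_ie_k-a_ke_i\,\rangle,\qquad(\Lambda^4Q)_L=R/I .
$$
An element of $K_L$ is represented by some $w\in R^6$ with $w\wedge a\in(\theta)$. Subtracting a multiple of $a$, we may assume $w\wedge a=\sum w_ia_i=0$. If $a_6$ is not in the prime ideal $(a_1,\dots,a_5)$, the $a_i$ form a regular sequence. Then $w$ is a combination of the Koszul relations $a_ie_k-a_ke_i$, and $K_L=0$.

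Otherwise we are in case (ii), and $a_6=\sum_{i\leq5}c_ia_i$ with $c_i\in\fm$. Put $t=e_6-\sum c_ie_i$, so that $t\wedge a=0$. Then $w-w_6t$ is a relation among $a_1,\dots,a_5$, hence a combination of Koszul relations. So $K_L=Rt$. In $\Lambda^2Q$ we have $a_kt=(t\wedge a)e_k=0$ for all $k$, so $It=0$. Finally, $t\wedge t=1+\sum c_i^2$ is a unit. Therefore
$$
w\longmapsto\frac{w\wedge t}{t\wedge t}\;t
$$
is a well-defined projection of $(\Lambda^2Q)_L$ onto $K_L$, with kernel $K^\perp_L$.
\end{proof}

\subsection{}
Now let $\kappa$ be a cover with $g\geq7$ and $\dim E\leq g-8$. Let $\kappa':\tX'\ra X'$ be an {\it arbitrary} point of $\cR_g$ with $pr_g(\kappa')=pr_g(\kappa)$. We mark the objects attached to $\kappa'$ with a prime. A principal polarization determines its theta divisor up to translation, so we may identify $(A',\Xi')$ with $(A,\Xi)$.

Let $U$ be the open set which Lemma \ref{open} provides for $\kappa$. At a mild point $\Sing\Xi$ has codimension at least $5$ in $A$, and $A\setminus U$ has codimension at least $7$. So \eqref{hyp} holds. This is a condition on $(A,\Xi)$ only, so Section \ref{secwedge} and the two lemmas above apply to both covers.

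\begin{proposition}\label{incl}
We have $\Sigma\subset\Sigma'$.
\end{proposition}

\begin{proof}
We first check that $\cI\subset\cI'$ at each point of $U\cap\Xi$. If the corresponding line bundle on $\tX'$ has $h^0=2$, then $\cI'$ is the unit ideal there. Otherwise it has $h^0=4$, and the point is singular on $\Xi$. By the choice of $U$, the corresponding line bundle on $\tX$ also has $h^0=4$. Then the two ideals agree by Lemma \ref{intrinsic}.

For $x\in\tX$, the sequence $0\ra\cL\ra\cL(\{x\}\times A)\ra\cL_x\ra0$ has a coboundary map $\epsilon_x:\cL_x\ra Q$. At a point $L$ it is dual to the evaluation of $H^0(\omega_{\tX}\otimes L^{-1})$ at $x$. Fix a smooth point $L$ of $\Xi$. This space of sections then has dimension $2$, and for general $(x,y)$ the evaluations at $x$ and $y$ are independent. So, with $\alpha=u(x+y)$, we obtain a nonzero section
$$
\delta(\epsilon_x\wedge\epsilon_y)\in H^0(\cI(\Xi)\otimes\alpha).
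$$
Since $\Xi$ is integral and meets $U$, it restricts to a nonzero section of $\cI'(\Xi)\otimes\alpha$ over $U$. By Lemma \ref{split} this lifts to a nonzero section of $\Lambda^2Q'\otimes\alpha$ over $U$. The lift extends to $A$ by $(*)$, because $\pd\Lambda^2Q'\leq5$ and $A\setminus U$ has codimension at least $7$. Proposition \ref{vanish}, applied to $\kappa'$, gives $\alpha\in\Sigma'$. Such $\alpha$ are dense in $\Sigma$, and $\Sigma'$ is closed.
\end{proof}

\section{\bf Isomorphy of the two covers}

It remains to recover the cover from the surface $\Sigma$, as Welters does in \cite{we2} for a general cover. On divisors of degree $0$, the map $u$ is, up to sign, the homomorphism $J\tX\ra\Pic^0P$ of Section \ref{secknown}, whose kernel is $\kappa^*JX$.

\begin{lemma}\label{bir}
Suppose $X$ has no $g^1_4$. Then $\tX$ has no $g^1_4$. Moreover, if $D_1,D_2\in\tX^{(2)}$ are distinct and $u(D_1)=u(D_2)$, then both are of the form $x+\iota x$. In particular, $u:\tX^{(2)}\ra\Sigma$ is birational.
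\end{lemma}

\begin{proof}
Let $f$ be a nonconstant function of degree at most $4$ on $\tX$. Its trace and norm are not both constant. So for some $c\in\bC$ the norm of $f-c$ is a nonconstant function of degree at most $4$ on $X$, a contradiction.

If $u(D_1)=u(D_2)$, the class of $D_1-D_2$ is $\iota$-invariant, so $D_1+\iota D_2\sim D_2+\iota D_1$. These effective divisors have degree $4$, hence are equal. Thus $D_1-\iota D_1=D_2-\iota D_2$. If $D_1$ is not of the form $x+\iota x$, then $D_1$ and $\iota D_1$ have disjoint supports. This forces $D_1\leq D_2$, so $D_1=D_2$. The same applies with $D_1$ and $D_2$ exchanged.
\end{proof}

\begin{theorem}\label{crit}
Let $\kappa:\tX\ra X$ be a point of $\cR_g$ with $g\geq7$. Suppose that $X$ has no $g^1_4$ and that $\dim E\leq g-8$ (for $g=7$, that $E$ is empty). Then $pr_g$ is injective at $\kappa$.
\end{theorem}

\begin{proof}
Let $\kappa'$ have the same Prym variety. By Lemma \ref{bir}, $\Sigma$ is a surface, while $\Sigma'$ is irreducible of dimension at most $2$. So Proposition \ref{incl} gives $\Sigma=\Sigma'$. By Lemma \ref{bir} again, there is a rational map $\psi$ from $\tX'\times\tX'$ to $\tX^{(2)}$ with
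$$
u(\psi(x,y))=u'(x+y).
$$
As $\tX$ is not hyperelliptic, $\tX^{(2)}$ embeds in $\Pic^2\tX$. A rational map from a smooth variety to an abelian variety is a morphism, so $\psi$ is a morphism.

Choose $y_1,y_2\in\tX'$ with $u'(y_1)\neq u'(y_2)$. By the rigidity lemma, the linear equivalence class of
$$
\psi(x,y_1)-\psi(x,y_2)
$$
does not depend on $x$. Since $\tX$ has no $g^1_4$, the divisor itself does not depend on $x$. It is nonzero, because its image under $u$ is $u'(y_1-y_2)$. Let $z$ be a point of its positive part. Then $\psi(x,y_1)=z+f(x)$ for a morphism $f:\tX'\ra\tX$, and $u\circ f$ differs from $u'$ by a constant. So $f$ is nonconstant. Both curves have genus $2g-1\geq2$, hence $f$ is an isomorphism.

Finally, $u'(x+\iota'x)$ is independent of $x$. So the infinitely many divisors $f(x)+f(\iota'x)$ have the same image under $u$. Lemma \ref{bir} gives $f(\iota'x)=\iota f(x)$, and $f$ is an isomorphism of covers.
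\end{proof}

\section{\bf The Clifford index and the exceptional locus}

We use two known results. First, a curve of genus at least $11$ has Clifford index at most $2$ if and only if it has a $g^1_4$ (see \cite{elms}). Second, Keem's extension of the Martens-Mumford theorem (\cite{ke}; see also \cite[Ch.~IV]{acgh}) says that a curve of genus $g\geq11$ without a $g^1_4$ satisfies
\begin{equation}\label{keem}
\dim W^1_d\leq d-5\qquad\text{for }5\leq d\leq g-3 .
\end{equation}
The count below is Mumford's \cite{mu2}, and its outcome for non-tetragonal curves is known (compare \cite{de,sv1}).

\begin{lemma}\label{exc}
If $g\geq11$ and $X$ has no $g^1_4$, then $\dim E\leq g-8$ for every cover $\kappa$ of $X$.
\end{lemma}

\begin{proof}
Let $L=(\kappa^*M)(B)\in E$ and $d=\deg M$. Taking norms shows that $D=\kappa_*B$ belongs to $|\omega_X\otimes M^{-2}|$, so $5\leq d\leq g-1$. Each pair $(M,D)$ comes from only finitely many $L$. It therefore suffices to bound the dimension of the set of such pairs for fixed $d$.

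If $d\geq g-2$, then $\deg D\leq2$, and $D$ determines $M$ up to finitely many choices. The dimension is at most $2\leq g-8$.

Let $d\leq g-3$ and $r=\dim|D|$. We claim that $r\leq g-d-3$. This is clear for $r=0$. If $r\geq1$, then $D$ contributes to the Clifford index, since $h^1(D)=h^0(M^2)\geq2$. Hence $2g-2-2d-2r\geq3$, which gives the claim. By \eqref{keem} the dimension is at most $(d-5)+(g-d-3)=g-8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
The theorem follows from Lemma \ref{exc} and Theorem \ref{crit}. If $\cliff X\geq5$, then $g\geq11$ because $\cliff X\leq(g-1)/2$, and $X$ has no $g^1_4$ because $\gon X\geq\cliff X+2$. This gives the corollary.
\end{proof}

\begin{remark}
For $\cliff X\geq6$, and so for the disproof of \cite[Theorem 0.1]{il}, Keem's theorem is not needed. We may take $M$ base point free, so that $M=f^*\cO(1)$ for some $f:X\ra\bP^1$. The space of such maps has tangent space $H^0(M^2)$, and $\mathrm{PGL}_2$ acts freely on it without changing $M$. Fix $e=\deg D$ and $r$. Then $M$ depends on at most $h^0(M^2)-3=g-3-e+r$ parameters, and $(M,D)$ on at most $g-3-(e-2r)$. For $r\geq1$ this is at most $g-9$. For $r=0$ the dimension is at most $\min(e,g-3-e)\leq(g-3)/2$, which is at most $g-8$ since $g\geq13$.
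\end{remark}

\section{\bf The tetragonal construction over a base of positive genus}\label{secerror}

This section is independent of the previous ones. It locates the error in \cite{il}; the numbering is that of the arXiv version.

The setting there is a simply ramified cover $\rho:X\ra Y$ of degree $4$, together with a cover $\kappa$ for which the curve of liftings to $\tX$ of the fibers of $\rho$ has two connected components. Let $\tC_1\subset\tX^{(4)}$ be one of them. It is a smooth curve with a map $\nu:\tC_1\ra Y$ of degree $8$ and a free involution $\sigma$ induced by $\iota$. Let $P_1$ be the Prym variety of $\sigma$. Regarding the points of $\tC_1$ as divisors on $\tX$ gives a homomorphism $s:J\tC_1\ra J\tX$, which maps $P_1$ to $P$. Proposition 3.3 of \cite{il} claims that $s$ kills the $2$-torsion subgroup $P_1[2]$, and the isomorphism $P_1\cong P$ behind the counter-examples is taken to be $s/2$.

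\begin{proposition}
If $g_Y\geq4$, then $s$ does not kill $P_1[2]$. The same holds for all $g_Y\geq1$ if neither $\nu$ nor $\rho\kappa$ factors through a connected \'etale double cover of $Y$.
\end{proposition}

\begin{proof}
For $z\in\tC_1$ we have $z+\iota z=(\rho\kappa)^*\nu(z)$ as divisors on $\tX$. On the Jacobians, and hence on their lattices $H_1(\,\cdot\,,\bZ)$, we therefore have
$$
s\sigma=\iota s,\qquad(1+\iota)s=(\rho\kappa)^*\nu_* .
$$
For $\gamma\in H_1(\tC_1,\bZ)$ the class $\gamma-\sigma\gamma$ lies in the lattice of $P_1$, and
\begin{equation}\label{obstruction}
s(\gamma-\sigma\gamma)=(1-\iota)s\gamma\equiv(\rho\kappa)^*\nu_*\gamma\pmod{2H_1(\tX,\bZ)}.
\end{equation}
If $s$ killed $P_1[2]$, the map $(\rho\kappa)^*\nu_*$ would thus vanish modulo $2$.

For a map of degree $8$ from a connected curve to $Y$, the image of the fundamental group has index at most $8$. So on $H_1(\,\cdot\,,\bZ/2)$ the push-forward has a cokernel of dimension at most $3$, and its adjoint, the pull-back, has a kernel of the same dimension. Both are zero if the map does not factor through a connected \'etale double cover. Hence $(\rho\kappa)^*\nu_*$ has rank at least $2g_Y-6$ modulo $2$, and rank $2g_Y$ under the additional hypothesis.
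\end{proof}

The proof in \cite{il} shows that the pull-back by $s$ of the Riemann form of $P$ is integral on $\frac12H_1(P_1,\bZ)$. In fact $s$ carries this lattice to a unimodular lattice in $H_1(P,\mathbb Q)$. But that lattice need not be $H_1(P,\bZ)$, which is what the argument requires. For $Y=\bP^1$ the obstruction \eqref{obstruction} vanishes, in accordance with Donagi's theorem. A large Clifford index, however, forces $g_Y$ to be large, since $\gon X\leq4\gon Y$.

\begin{thebibliography}{99}

\bibitem{acgh} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, {\it Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem{de} O. Debarre, Sur les vari\'et\'es de Prym des courbes t\'etragonales, {\it Ann. Sci. \'Ecole Norm. Sup.} 21 (1988), 545--559.

\bibitem{dp} C. De Concini, P. Pragacz, On the class of Brill-Noether loci for Prym varieties, {\it Math. Ann.} 302 (1995), 687--697.

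\bibitem{do} R. Donagi, The tetragonal construction, {\it Bull. Amer. Math. Soc.} 4 (1981), 181--185.

\bibitem{elms} D. Eisenbud, H. Lange, G. Martens, F.-O. Schreyer, The Clifford dimension of a projective curve, {\it Compositio Math.} 72 (1989), 173--204.

\bibitem{fs} R. Friedman, R. Smith, The generic Torelli theorem for the Prym map, {\it Invent. Math.} 67 (1982), 473--490.

\bibitem{il} E. Izadi, H. Lange, Counter-examples of high Clifford index to Prym-Torelli, {\it J. Algebraic Geom.} 21 (2012), 769--787; arXiv:1001.3610.

\bibitem{jp} T. J\'ozefiak, P. Pragacz, Ideals generated by Pfaffians, {\it J. Algebra} 61 (1979), 189--198.

\bibitem{ka} V. Kanev, The global Torelli theorem for Prym varieties at a generic point, {\it Math. USSR Izv.} 20 (1983), 235--257.

\bibitem{ke} C. Keem, On the variety of special linear systems on an algebraic curve, {\it Math. Ann.} 288 (1990), 309--322.

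\bibitem{ln} M. Lahoz, J. C. Naranjo, Theta-duality on Prym varieties and a Torelli theorem, {\it Trans. Amer. Math. Soc.} 365 (2013), 5051--5069.

\bibitem{mu1} D. Mumford, Theta characteristics of an algebraic curve, {\it Ann. Sci. \'Ecole Norm. Sup.} 4 (1971), 181--192.

\bibitem{mu2} D. Mumford, Prym varieties I, in {\it Contributions to analysis}, Academic Press, 1974, 325--350.

\bibitem{na} J. C. Naranjo, Fourier transform and Prym varieties, {\it J. Reine Angew. Math.} 560 (2003), 221--230.

\bibitem{sv1} R. Smith, R. Varley, A Riemann singularities theorem for Prym theta divisors, with applications, {\it Pacific J. Math.} 201 (2001), 479--509.

\bibitem{sv2} R. Smith, R. Varley, The Pfaffian structure defining a Prym theta divisor, in {\it The geometry of Riemann surfaces and abelian varieties}, Contemp. Math. 397, Amer. Math. Soc., 2006.

\bibitem{ve} A. Verra, The Prym map has degree two on plane sextics, in {\it The Fano Conference}, Univ. Torino, 2004, 735--759.

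\bibitem{we1} G. Welters, A theorem of Gieseker-Petri type for Prym varieties, {\it Ann. Sci. \'Ecole Norm. Sup.} 18 (1985), 671--683.

\bibitem{we2} G. Welters, Recovering the curve data from a general Prym variety, {\it Amer. J. Math.} 109 (1987), 165--182.

\end{thebibliography}

\end{document}
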